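\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[width=15cm,height=24cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Flat valleys and the threshold energy of spherical spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the percolation transition of the almost stationary points of the
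spherical $p$-spin Hamiltonian. At the threshold energy they form connected
valleys containing arbitrarily many almost orthogonal configurations. At any
lower energy, every valley is covered by a number of small balls that does not
grow with the dimension. This proves a precise form of the picture proposed by
Cugliandolo, Kurchan and Laloux. As a consequence, low temperature Langevin
dynamics started from \emph{any} configuration below the threshold stays in
boundedly many small balls for an exponentially long time. The finiteness of
stable valleys holds for all mixed models.
\end{abstract}
\maketitle

\section{Introduction}

How far can one travel in a random landscape of high dimension without meeting
a slope? At which energy do the nearly flat regions join up? Can a slow
dynamics keep wandering once it is deeper than that energy? We answer these
questions for the spherical $p$-spin model.

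An answer was predicted by Cugliandolo and Kurchan \cite{CK93} and by Kurchan
and Laloux \cite{KL96}. At a threshold energy $-E_\infty$, the states should be
marginally stable and linked by flat directions, along which the dynamics
drifts forever. Deeper states should be cut off by extensive barriers. For this
reason the threshold is commonly regarded as a percolation point of the
landscape; see the discussion in \cite{KD25}.

The rigorous results that we know of concern special minima or special initial
conditions. Auffinger, Ben Arous and \v Cern\'y \cite{ABC13} showed that
critical points of bounded index do not occur above $-E_\infty$. Bands around
deep or typical minima are known to carry the Gibbs measure at low temperature
and to trap the dynamics \cite{Sub17,GJ19,DS20,BJ24}. From a random start, and
on dimension-free time scales, low temperature Langevin dynamics reaches the
threshold without crossing it \cite{Sel24} and does not find stable minima
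\cite{HS25}. These results do not describe an arbitrary point slightly below the
threshold. The Hessian need not be positive there: the mean number of saddles
is exponentially large \cite{ABC13}, and saddles are expected close to the
minima \cite{RBC19}. An almost stationary point may thus have a few soft
directions. These could turn from one point to the next and carry a valley of
unbounded size.

We prove that this never happens, simultaneously at all points of the sphere,
and that the threshold is sharp. Our theorems are about almost stationary
points. The stronger prediction that entire sublevel sets stop percolating at
the same energy is not proved here; see Remark~\ref{r:open}.

Section~\ref{s:results} states the results. Section~\ref{s:central} contains
the main argument, a comparison of two volumes of Kac--Rice type. A long valley
contains $M$ points in the position of a regular simplex. We add to the
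Hamiltonian a small function which depends on these points. This makes the
landscape more likely by an exponential factor whose rate grows with $M$. It
also changes the Hessian determinants, but by a smaller factor, precisely
because the spectrum is at a positive distance from zero. On the other hand the
valley can still be followed in the new landscape, one soft direction at a
time, so the $M$ points can be recovered at the entropy cost of a single point.
For large $M$ the two facts force the valley to be improbable.

In Section~\ref{s:geometry} we construct long valleys down to the threshold, by
a variant of Subag's Hessian descent \cite{Sub21}, and deduce the percolation
transition. Section~\ref{s:dynamics} treats the dynamics. The one input from
random matrix theory, a semicircle law holding at all points at once, is proved
in Appendix~\ref{a:hessian}.

\section{Notations and main results}
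\label{s:results}

Fix a polynomial $\xi(t)=\sum_{p=1}^P a_p^2t^p$ with $\xi''(1)>0$. For
$x\in\R^N$ let
\begin{equation}
  f(x)=\frac1{\sqrt N}\sum_{p=1}^P a_p\sum_{i_1,\dots,i_p=1}^N
  J_{i_1,\dots,i_p}\,x_{i_1}\cdots x_{i_p},
\end{equation}
where the couplings are independent standard Gaussian variables. Then
$\E f(x)f(y)=\xi(\<x,y\>)/N$. The restriction of $f$ to the unit sphere $S$ is
the energy per spin of the mixed spherical model, whose Hamiltonian is
$H_N(\sqrt N x)=Nf(x)$. The \emph{pure} model is the case $\xi(t)=t^p$, $p\ge3$.

We write $D$ for Euclidean derivatives, and $\nabla$, $\nabla^2$, $\Delta$ for
the gradient, Hessian and Laplacian of $S$. Balls are closed and Euclidean. Put
\begin{equation}
  \sigma=\sqrt{\xi''(1)},\qquad r(x)=-\<x,Df(x)\>.
\end{equation}
The Hessian $\nabla^2f(x)$ is the restriction of $D^2f(x)+r(x)I$ to $x^\perp$,
and the bulk of the spectrum of $D^2f(x)$ fills $[-2\sigma,2\sigma]$. The
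almost stationary points at which the bulk of the Hessian is positive form the
set
\begin{equation}
  Z(\gamma,\eps)=\{x\in S:\ |\nabla f(x)|\le\gamma,\ r(x)\ge2\sigma+\eps\}.
\end{equation}
Nothing is required of the extreme eigenvalues, so $Z(\gamma,\eps)$ may contain
saddles and degenerate points. We say that an event holds \emph{with high
probability} if it has probability at least $1-3e^{-N}$ for all large $N$. The
constants in the statements below do not depend on $N$.

\begin{theorem}
\label{t:finite}
For every $\xi$ and all $\eps,\delta>0$ there exist $\gamma>0$ and $n<\infty$
such that, with high probability, every connected component of
$Z(\gamma,\eps)$ is contained in a union of $n$ balls of radius $\delta$.
\end{theorem}

From now on in this section we consider the pure model. There $r=-pf$, so that
$r>2\sigma$ if and only if $f<-E_\infty$, where
\begin{equation}
  E_\infty=2\sqrt{\frac{p-1}p}
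\end{equation}
is the threshold of \cite{ABC13}. Between $-E_\infty$ and $E_\infty$ the
situation is the opposite of Theorem~\ref{t:finite}.

\begin{theorem}
\label{t:paths}
Let $\gamma,T>0$. With high probability, every $x\in S$ with
$|f(x)|\le E_\infty$ is the starting point of a continuous path
$(x_t)_{0\le t\le T}$ in $S$ such that, for all $t,t'\in[0,T]$,
\begin{gather*}
  |f(x_t)-f(x)|\le\gamma,\qquad
  |\nabla f(x_t)|\le e^{-(p-1)t/2}|\nabla f(x)|+\gamma,\\
  \big|\<x_t,x_{t'}\>-e^{-|t-t'|/2}\big|\le\gamma .
\end{gather*}
\end{theorem}

Together the two theorems give the percolation transition. For $E\in\R$ let
\[
  Z_E(\gamma)=\{x\in S:\ |\nabla f(x)|\le\gamma,\ |f(x)-E|\le\gamma\}.
\]

\begin{corollary}
\label{c:threshold}
\begin{itemize}
\item[(a)] Let $|E|\le E_\infty$. For all $\gamma>0$ and $n<\infty$, with high
probability some component of $Z_E(\gamma)$ contains $n$ points whose mutual
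inner products are at most $\gamma$ in absolute value.
\item[(b)] Let $|E|>E_\infty$. For every $\delta>0$ there exist $\gamma>0$ and
$n<\infty$ such that, with high probability, every component of $Z_E(\gamma)$
is contained in $n$ balls of radius $\delta$.
\end{itemize}
\end{corollary}

Theorem~\ref{t:finite} also yields extensive barriers, uniformly over the
sphere: below the threshold, a basin cannot be both large and shallow.

\begin{corollary}
\label{c:depth}
For all $\eps,\delta>0$ there exist $\theta>0$ and $n<\infty$ such that the
following holds with high probability. For every $u\le-E_\infty-\eps$, each
component of $\{x\in S:f(x)\le u\}$ on which $f\ge u-\theta$ is contained in
$n$ balls of radius $\delta$.
\end{corollary}

Finally, let $(X_t)$ be the Langevin dynamics at inverse temperature $\beta$,
that is, the diffusion on $S$ with generator
\begin{equation}
  \label{e:generator}
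  \frac1{\beta N}\Delta-\<\nabla f,\nabla\,\cdot\,\>.
\end{equation}
For $\beta=\infty$ this is the gradient flow. Write $P_x$ for its law given $f$
and $X_0=x$.

\begin{theorem}
\label{t:langevin}
For all $\eps,\delta>0$ there exist $\beta_0,n<\infty$ such that the following
holds with high probability. For every $\beta\ge\beta_0$ and every $x\in S$
with $f(x)\le-E_\infty-\eps$,
\[
  P_x\big[\{X_t:0\le t\le e^N\}\text{ is contained in $n$ balls of radius }
  \delta\big]\ge1-e^{-N}.
\]
For $\beta=\infty$ the whole forward trajectory is contained in $n$ such balls.
\end{theorem}

\begin{remark}
The initial point in Theorem~\ref{t:langevin} may be any function of the
disorder. It need not be close to a typical minimum, or to a nondegenerate one.
\end{remark}

\begin{remark}
\label{r:open}
In the physics literature one also expects that the sublevel sets $\{f\le u\}$
have no large component for $u<-E_\infty$; see \cite{KD25}.
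Corollary~\ref{c:depth} establishes a statement of this kind only for shallow
components. A general path in a sublevel set may climb steep slopes, on which
it has exponentially many ways to continue. The first step in the proof of
Lemma~\ref{l:upper} then fails, and we leave that question open.
\end{remark}

\section{Proof of the central estimate}
\label{s:central}

This section proves Theorem~\ref{t:finite}. It is enough to treat $\delta$
small in terms of $\xi$ and $\eps$. Constants $C$, and those implicit in
$O(\cdot)$, depend only on $\xi$ and $\eps$. Terms $o(N)$ may depend on all the
fixed parameters, but are uniform in everything else.

Let $\cH$ be the finite-dimensional Hilbert space of polynomials on $\R^N$ with
reproducing kernel $\xi(\<x,y\>)$, and let $(\cdot,\cdot)$ and $\|\cdot\|$ be
its inner product and norm. The law of $f$ has a density on $\cH$ proportional
to $\exp(-N\|f\|^2/2)$. For $g\in\cH$ we extend $\nabla g$ to $\R^N$ by
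\[
  V_g(x)=Dg(x)-\<x,Dg(x)\>x,
\]
which is linear in $g$. Let $\nu$ be the semicircle law on $[-2\sigma,2\sigma]$.

\begin{lemma}
\label{l:good}
There exist $K_0=K_0(\xi)$ and $\kappa_N\to0$ such that
$\Pro[f\in\cG]\ge1-2e^{-N}$ for large $N$, where $\cG\subset\cH$ is defined by
the following two conditions.
\begin{itemize}
\item[(G1)] On the ball of radius $2$, $f$ and all its derivatives have
operator norm at most $K_0$.
\item[(G2)] For every $x\in S$, the distribution function of the eigenvalues of
$D^2f(x)$ is uniformly within $\kappa_N$ of that of $\nu$.
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{a:hessian}. For $f\in\cG$ and $y\in S$, let
$A(y)$ be the matrix $D^2f(y)$ with its eigenvalues truncated to
$[-2\sigma,2\sigma]$. Since $DV_f(y)=D^2f(y)+r(y)I+y\,Dr(y)^{\mathsf T}$, we have
\begin{equation}
  \label{e:DV}
  DV_f(y)=A(y)+r(y)I+R(y),\qquad \|R(y)\|\le C,\qquad
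  \rank R(y)\le k_N=o(N).
\end{equation}
For $\lambda\ge2\sigma+\eps/2$ we have $A(y)+\lambda I\ge\frac\eps2I$ and, by (G2),
\begin{equation}
  \label{e:det}
  \log\det(A(y)+\lambda I)=N\Omega(\lambda)+o(N),\qquad
  \Omega(\lambda)=\int\log(\lambda+t)\,\nu(dt).
\end{equation}
This is the determinant exponent of the Kac--Rice computations in
\cite{Fyo04,ABC13}. We will use only the bound
\begin{equation}
  \label{e:Omega}
  \Omega'(\lambda)=\frac{\lambda-\sqrt{\lambda^2-4\sigma^2}}{2\sigma^2}
  \le\frac1\sigma .
\end{equation}

The next lemma says that a small number of soft directions carries little
entropy.

\begin{lemma}
\label{l:cover}
Let $Y\subset\R^m$ have diameter at most $d$, and let $\Psi:Y\to\R^m$ satisfy
$|\Psi|\le\alpha$. Let $L,R$ be matrices with $|Lu|\ge a|u|$ for all $u$ and
$\rank R\le k$. Assume that
\[
  |\Psi(y)-\Psi(y')-(L+R)(y-y')|\le\tfrac a2|y-y'|,\qquad y,y'\in Y.
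\]
Then $Y$ is a union of at most $(1+4\|R\|d/\alpha)^k$ sets of diameter at most
$6\alpha/a$.
\end{lemma}

\begin{proof}
The set $R(Y)$ lies in a $k$-dimensional ball of radius $\|R\|d$. Cover it by
$(1+4\|R\|d/\alpha)^k$ balls of radius $\alpha/2$. If $Ry$ and $Ry'$ lie in the
same ball, then $a|y-y'|\le|L(y-y')|\le3\alpha+\frac a2|y-y'|$.
\end{proof}

We now fix the parameters. Let $M$ be an integer, large in terms of
$\xi,\eps,\delta$, and set
\begin{equation}
  \eta=M^{-2/3},\qquad w=M^{-2},\qquad \tau=M^{-5},\qquad
  \rho=\tau^2,\qquad\gamma=\tau^3 .
\end{equation}
A \emph{chain} of length $n$ is a sequence $y^1,\dots,y^n$ in $S$, at mutual
distances at least $\delta$, such that each $y^j$ with $j\ge2$ is within
$2\delta$ of an earlier point. A \emph{type} is a pair $(z,\lambda)$ of the
following kind. The point $z$ belongs to a fixed $\tau/10$-net of the unit
ball, of size at most $(30/\tau)^N$, and satisfies
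\[
  q:=|z|^2\le1-\delta^2/4 .
\]
The number $\lambda\le K_0$ belongs to $2\sigma+\eps+\tau\{0,1,2,\dots\}$.
Points $y_1,\dots,y_M\in S$ \emph{have type} $(z,\lambda)$ if, for all $i\ne j$,
\begin{equation}
  \label{e:type}
  |\<y_i,y_j\>-q|\le\tau,\qquad|\<y_i,z\>-q|\le\tau,\qquad
  |r(y_i)-\lambda|\le\tau .
\end{equation}
We extract such points by Ramsey's theorem, as is done in overlap gap arguments
\cite{GK23}.

\begin{lemma}
\label{l:ramsey}
There exists $n$, independent of $N$, such that for $f\in\cG$ every chain of
length $n$ in $Z(\gamma,\eps)$ contains $M$ points having some type.
\end{lemma}

\begin{proof}
Let $M'=\lceil10/\tau\rceil$. If $n$ is large, the pigeonhole principle and
Ramsey's theorem give $M+M'$ points of the chain with two properties. Their
values of $r$ lie in one interval $[\lambda,\lambda+\tau)$ of the grid, and
their mutual inner products lie in one interval $I$ of length $\tau/10$. Let
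$z_0$ be the average of the last $M'$ points, and $y_1,\dots,y_M$ the others.
Then $\<y_i,z_0\>\in I$, and $|z_0|^2$ is within $2/M'$ of $I$. A point $z$ of
the net within $\tau/10$ of $z_0$ satisfies \eqref{e:type}. Since
$\<y_1,y_2\>\le1-\delta^2/2$, we also get $q\le1-\delta^2/4$.
\end{proof}

Fix this $n$ and a type $(z,\lambda)$. Let $X=(x_1,\dots,x_M)\in(\R^N)^M$. We
call the pair $(f,X)$ \emph{admissible} if
\begin{itemize}
\item $f\in\cG$ and $|V_f(x_i)|\le\rho$ for all $i$;
\item the set $Z(\gamma,\eps)$ of $f$ contains a chain of length $n$, which
contains points $y_1,\dots,y_M$ of type $(z,\lambda)$ with $|x_i-y_i|\le\tau$.
\end{itemize}
Admissible pairs form a closed set. Let $\mathcal B$ be the event that
$f\in\cG$ and that $Z(\gamma,\eps)$ contains a chain of length $n$ with $M$
points of type $(z,\lambda)$. Let $\omega$ be the volume of a ball of radius
$\rho$ in $\R^N$.

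Instead of counting critical points, which a valley need not contain, we
measure volumes of approximate critical points. Such volumes are also used in
\cite{HS23}.

\begin{lemma}
\label{l:lower}
On $\mathcal B$,
\[
  \vol\{X:(f,X)\text{ is admissible}\}\ge
  e^{-o(N)}\big[(1-3w)^N\omega\,e^{-N\Omega(\lambda)}\big]^M .
\]
\end{lemma}

\begin{proof}
Let $y$ be one of the points $y_i$, and let $u$ be uniform in the ellipsoid
$|(A(y)+\lambda I)u|\le(1-3w)\rho$. Then $|u|\le C\rho\le\tau$. By \eqref{e:DV}
and Taylor's formula,
\[
  |V_f(y+u)|\le\gamma+(1-3w)\rho+|R(y)u|+C(\tau+\rho)\rho .
\]
The first and last terms are at most $w\rho$. The mean of $|R(y)u|^2$ is at
most $C\rho^2k_N/N$, so $|R(y)u|\le w\rho$ on at least half of the ellipsoid
when $N$ is large. On that half $|V_f(y+u)|\le\rho$. The volume of the
ellipsoid is given by \eqref{e:det}, and the $M$ points are chosen separately.
\end{proof}

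We come to the perturbation. For $x\in\R^N$ and $v=x-z$, put
\begin{equation}
  h_x(y)=\Theta(\<v,y\>,\<z,y\>),\qquad
  \Theta(s,c)=s\big(\xi'(c+s)-\xi'(c)\big).
\end{equation}
Differentiating the reproducing identity at $x$ and at $z$ shows that
$h_x\in\cH$ and
\begin{equation}
  \label{e:reproduce}
  (g,h_x)=\<Dg(x)-Dg(z),x-z\>,\qquad g\in\cH .
\end{equation}
Write $v_i=x_i-z$ and $h_X=\sum_ih_{x_i}$. If $(f,X)$ is admissible, then by
\eqref{e:type}
\begin{equation}
  \label{e:gram}
  \<v_i,z\>=O(\tau),\qquad\<v_i,v_j\>=(1-q)\delta_{ij}+O(\tau).
\end{equation}
In particular $X$ belongs to the convex set
\[
  \cK=\Big\{X:\ \max_i|x_i|\le2,\quad
  \sum_i\<v_i,y\>^2\le2|y|^2\text{ for all }y\in\R^N\Big\}.
\]

\begin{lemma}
\label{l:test}
\begin{itemize}
\item[(a)] For $X\in\cK$, the derivatives of $h_X$ of order at most $3$ are
bounded by $C$ on the ball of radius $2$, and $\|h_X\|^2\le CM$.
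\item[(b)] The map $W(X)=(V_{h_X}(x_i))_{i\le M}$ is $C\sqrt M$-Lipschitz on
$\cK$.
\item[(c)] Let $(f,X)$ be admissible. Then
\[
  (f,h_X)\le-M\lambda(1-q)+C\sqrt M .
\]
Moreover, let $U_{ij}$ be the derivative of $x\mapsto V_{h_x}(x_i)$ at $x=x_j$.
Up to a matrix of rank at most $2$ and norm at most $C$, we have
$U_{ij}=(b\,\delta_{ij}+O(\tau))I$, where
\begin{equation}
  \label{e:b}
  0\le b:=\xi'(1)-\xi'(q)+(1-q)\xi''(1)\le2\sigma^2(1-q).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(a) The polynomial $\Theta$ is divisible by $s^2$. Hence each term in a
derivative of $h_{x_j}$ contains at least two inner products with $v_j$, the
other factors being bounded. The sum over $j$ is bounded by the Cauchy--Schwarz
inequality and the definition of $\cK$. The bound on $\|h_X\|^2$ follows from
\eqref{e:reproduce} with $g=h_X$.

(b) The derivative of $x\mapsto V_{h_x}(y)$ in the direction $u$ is
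\begin{equation}
  \label{e:U}
  (I-yy^{\mathsf T})\big[\Theta_s\,u+\<u,y\>(\Theta_{ss}\,v+\Theta_{sc}\,z)\big],
\end{equation}
with $\Theta$ evaluated at $s=\<v,y\>$, $c=\<z,y\>$. Both $\Theta_s$ and
$\Theta_{sc}$ are $O(|s|)$. On $\cK$ we have $\sum_j\<v_j,y\>^2\le C$ for
$|y|\le2$, and $|\sum_j\alpha_jv_j|^2\le2\sum_j\alpha_j^2$. Therefore the sum
over $j$ of \eqref{e:U}, taken at $(x,u)=(x_j,u_j)$, has norm at most
$C(\sum_j|u_j|^2)^{1/2}$. By (a), $V_{h_X}(y)$ is also $C$-Lipschitz in $y$. So
each of the $M$ components of $W$ is $C$-Lipschitz.

(c) We have $Df(x_i)=V_f(x_i)-r(x_i)x_i=-\lambda x_i+O(\tau)$, and
$|\sum_iv_i|\le\sqrt{2M}$. The first claim follows from \eqref{e:reproduce} and
\eqref{e:gram}. For the second, \eqref{e:U} equals $\Theta_sI$ up to a matrix of
rank at most $2$, and
\[
  \Theta_s=\xi'(c+s)-\xi'(c)+s\,\xi''(c+s).
\]
By \eqref{e:gram} it is evaluated at $s=(1-q)\delta_{ij}+O(\tau)$ and
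$c=q+O(\tau)$. Finally \eqref{e:b} holds because $0\le\xi''\le\sigma^2$ on
$[0,1]$.
\end{proof}

For $g\in\cH$, let $\cX(g)$ be the set of $X$ such that $(g-\eta h_X,X)$ is
admissible. In the following deterministic bound, the first factor is the
entropy of one point rather than of $M$ points. This is where the chain is
used.

\begin{lemma}
\label{l:upper}
For every $g\in\cH$,
\[
  \vol\cX(g)\le(3/\delta)^Ne^{o(N)}
  \big[(1+2w)^N\omega\,e^{-N\Omega(\lambda-\eta b)}\big]^M .
\]
\end{lemma}

\begin{proof}
We may assume that $\cX(g)$ is not empty. Then, by (G1) and
Lemma~\ref{l:test}(a), $V_g$ and its first two derivatives are bounded by $C$
on the ball of radius $2$.

\emph{Step 1: following the chain.} Let $Y$ be the set of all points of all
chains that witness the admissibility of $(g-\eta h_X,X)$ for some
$X\in\cX(g)$. Let $y\in Y$. Applying \eqref{e:DV} to the corresponding
$f=g-\eta h_X$, and using Lemma~\ref{l:test}(a), we get
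\[
  |V_g(y)|\le\gamma+C\eta\le\eps\delta/12,\qquad DV_g(y)=L+R+O(\eta),
\]
with $L\ge\eps I$, $\|R\|\le C$ and $\rank R\le k_N$. Let $B$ be a ball of
radius $3\delta$ that meets $Y$, and take $L,R$ from one point of $Y\cap B$.
Lemma~\ref{l:cover} applies to $V_g$ on $Y\cap B$, with $a=\eps/2$ and
$\alpha=\eps\delta/12$, as soon as $C(\delta+\eta)\le\eps/4$. Thus $Y\cap B$ is
covered by $e^{o(N)}$ balls of radius $\delta$.

The first point of a chain lies in one of $(3/\delta)^N$ fixed balls of radius
$\delta$ covering $S$. Suppose that such balls have been chosen for
$y^1,\dots,y^{j-1}$. Then $y^j$ lies in a ball of radius $3\delta$ concentric
with one of them, so there are $e^{o(N)}$ choices for its ball. Since $n$ and
$M$ are fixed, $\cX(g)$ is a union of $(3/\delta)^Ne^{o(N)}$ sets, each
contained in a product of $M$ balls of radius $2\delta$.

\emph{Step 2: localization.} Define
\[
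  \Psi(X)=\big(V_{g-\eta h_X}(x_i)\big)_{i\le M}
  =\big(V_g(x_i)\big)_{i\le M}-\eta W(X).
\]
On $\cX(g)$ we have $|\Psi_i|\le\rho$ for all $i$. Take one of the sets from
Step 1 and a point $X^*$ in it. Let $f^*=g-\eta h_{X^*}$, let $y_i^*$ be the
associated points of $S$, and let $A_i,R_i$ be the matrices of \eqref{e:DV} for
$f^*$ at $y_i^*$. By Lemma~\ref{l:test}(a,b), for $X,X'$ in this set,
\[
  \Big|\Psi(X)-\Psi(X')-\bigoplus_i(A_i+\lambda I+R_i)\,(X-X')\Big|
  \le C(\delta+\eta\sqrt M)\,|X-X'| .
\]
Since $\eta\sqrt M=M^{-1/6}$, Lemma~\ref{l:cover} applies with $a=\eps/2$ and
$\alpha=\sqrt M\rho$. It splits the set into $e^{o(N)}$ pieces of diameter at
most $d=C\sqrt M\rho$.

\emph{Step 3: the Jacobian.} Take one piece, choose a new point $X^*$ in it, and
define $f^*$ and $A_i$ as before. By the chain rule, the derivative of $\Psi_i$
with respect to $x_j$ at $X^*$ is $\delta_{ij}DV_{f^*}(x_i^*)-\eta U_{ij}$.
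Hence \eqref{e:DV} and Lemma~\ref{l:test}(c) give
\[
  D\Psi(X^*)=\bigoplus_iL_i+R^*+O(M\tau),\qquad L_i=A_i+(\lambda-\eta b)I,
\]
where $\|R^*\|\le CM$ and $\rank R^*\le Mk_N+2M^2$. The second derivatives of
each $\Psi_i$ are bounded by $CM$. So, on the piece, $\Psi_i(X)$ differs from
\[
  \Psi_i(X^*)+L_i(x_i-x_i^*)+\big(R^*(X-X^*)\big)_i
\]
by at most $CM(\tau+d)d\le w\rho$. Split the piece into $e^{o(N)}$ parts on each
of which $R^*X$ varies by at most $w\rho$. On each part, $L_ix_i$ lies in a
fixed ball of radius $(1+2w)\rho$, for every $i$. Since
$\lambda-\eta b\ge2\sigma+\eps/2$, the bound follows from \eqref{e:det}.
\end{proof}

We can now compare the two volumes.

\begin{proof}[Proof of Theorem~\ref{t:finite}]
Let $\varphi$ be the density of $f$ on $\cH$. Let $(f,X)$ be admissible and
$g=f+\eta h_X$. By Lemma~\ref{l:test}(a,c),
\begin{align*}
  \frac{\varphi(f)}{\varphi(g)}
  &=\exp\Big\{N\eta\,(f,h_X)+\frac{N\eta^2}2\|h_X\|^2\Big\}\\
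  &\le\exp\big\{-NM^{1/3}\lambda(1-q)+CN\big\}.
\end{align*}
For fixed $X$ the map $f\mapsto g$ is a translation of $\cH$. Using Fubini's
theorem before and after this change of variables,
\[
  \E\vol\{X:(f,X)\text{ is admissible}\}
  \le e^{-NM^{1/3}\lambda(1-q)+CN}\int\vol\cX(g)\,\varphi(g)\,dg .
\]
Insert Lemma~\ref{l:lower} on the left and Lemma~\ref{l:upper} on the right. By
\eqref{e:Omega} and \eqref{e:b},
\[
  M\big(\Omega(\lambda)-\Omega(\lambda-\eta b)\big)\le\frac{M\eta b}\sigma
  \le2\sigma M^{1/3}(1-q).
\]
Since $Mw\le1$, we obtain
\begin{equation}
  \label{e:central}
  \frac1N\log\Pro[\mathcal B]
  \le\log\frac3\delta+C-M^{1/3}(1-q)(\lambda-2\sigma)+o(1).
\end{equation}
Here $(1-q)(\lambda-2\sigma)\ge\delta^2\eps/4$, and the number of types is at
most $(30M^5)^Ne^{o(N)}$. Take $M$ so large that $M^{1/3}\delta^2\eps/4$ exceeds
$\log(90M^5/\delta)+C+2$. Then Lemmas~\ref{l:good} and~\ref{l:ramsey} show that,
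with high probability, $f\in\cG$ and $Z(\gamma,\eps)$ contains no chain of
length $n$.

On this event, take a component of $Z(\gamma,\eps)$ and a maximal subset of it
with mutual distances at least $\delta$. The balls of radius $\delta$ around
these points cover the component. By connectedness, the graph that joins two of
the points when their distance is at most $2\delta$ is connected. If it had $n$
vertices or more, it would contain a chain of length $n$.
\end{proof}

\section{The geometry of the valleys}
\label{s:geometry}

In this section and the next, the model is pure and $f\in\cG$. We fix a constant
$K\ge2$ which bounds $|f|$, $|\nabla f|$ and $\|\nabla^2f\|$ on $S$, as well as
the Lipschitz constants of $f$ and $|\nabla f|$.

\subsection{Proof of Theorem~\ref{t:paths}}

As in \cite{Sub21}, we take many small orthogonal steps along eigenvectors of
the Hessian. We use eigenvalues close to zero, and we must also control the
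third derivative.

\begin{lemma}
\label{l:soft}
For every $\kappa>0$ there exists $c>0$ such that the following holds for large
$N$. For all $x\in S$ and $\lambda_0\in[-2\sigma,2\sigma]$ there is a subspace
of dimension at least $cN$ whose unit vectors $v$ satisfy
\[
  |D^2f(x)v-\lambda_0v|\le\kappa,\qquad D^3f(x)(v,v,\nabla f(x))\le\kappa .
\]
\end{lemma}

\begin{proof}
Let $\phi:\R\to[0,1]$ be a translate of a fixed smooth function, supported in
$[\lambda_0-\kappa,\lambda_0+\kappa]$ and equal to $1$ on the middle half of
this interval. Let $\chi$ be a primitive of $\phi$, and put
$\Lambda(y)=N^{-1}\tr\chi(D^2f(y))$. By (G2), $\Lambda$ is within $O(\kappa_N)$
of a constant on $S$. By (G1), its second derivative along unit speed geodesics
is at most $C(1+\|\phi'\|_\infty)$ in absolute value. Hence its first derivative
is $o(1)$, uniformly. With $B=D^2f(x)$ and
$Q=D^3f(x)(\cdot,\cdot,\nabla f(x))$, this says that $\tr[\phi(B)Q]=o(N)$.

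By (G2) again, $\tr\phi(B)\ge c_1N$, where $c_1>0$ depends only on $\kappa$ and
$p$. Compress $Q$ to the spectral subspace of $B$ for
$[\lambda_0-\kappa,\lambda_0+\kappa]$. Let $U$ be spanned by the eigenvectors of
the compression with eigenvalue at most $\kappa$. Then
\[
  o(N)=\tr[\phi(B)Q]\ge\kappa c_1N-(C+\kappa)\dim U,
\]
so $U$ has the required properties.
\end{proof}

Let $\kappa,s>0$ be small, and put $y_0=x$ and $\lambda_0=pf(x)$. Note that
$|\lambda_0|\le pE_\infty=2\sigma$. Let
\[
  G=|\nabla f|^2=|Df|^2-p^2f^2\quad\text{on }S.
\]
Given $y_0,\dots,y_j$ with $j\le T/s^2$, choose a unit vector $v$ in the
subspace of Lemma~\ref{l:soft} at $y_j$, orthogonal to $y_0,\dots,y_j$, to
$\nabla f(y_j)$ and to $\nabla G(y_j)$. This is possible for large $N$. Follow
the geodesic in the direction $v$ to $y_{j+1}=y_j\cos s+v\sin s$. Then
$\<y_i,y_j\>=(\cos s)^{|j-i|}$.

Write $e_j=|f(y_j)-f(x)|$. At $y_j$ we have
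$D^2f\,v=pf\,v+O(\kappa+e_j)$. For a homogeneous polynomial $F$ of degree $m$,
$\nabla^2F(v,v)=D^2F(v,v)-mF$. Hence $\nabla^2f(v,v)=O(\kappa+e_j)$ and, as
$\<Df,v\>=0$,
\begin{align*}
  \nabla^2G(v,v)={}&2|D^2f\,v|^2+2D^3f(v,v,Df)-(2p-2)|Df|^2\\
  &-2p^2f\,D^2f(v,v)+2p^3f^2 .
\end{align*}
Substitute $Df=\nabla f+pf\,y_j$ and $D^3f(v,v,y_j)=(p-2)D^2f(v,v)$. The terms
in $f^2$ cancel, and
\begin{align*}
  \nabla^2G(v,v)&=2D^3f(v,v,\nabla f)-2(p-1)G+O(\kappa+e_j)\\
  &\le-2(p-1)G+C(\kappa+e_j).
\end{align*}
The first derivatives of $f$ and $G$ along $v$ vanish. By Taylor's formula,
\begin{align*}
  e_{j+1}&\le e_j+C(\kappa+s+e_j)s^2,\\
  G(y_{j+1})&\le(1-(p-1)s^2)\,G(y_j)+C(\kappa+s+e_j)s^2 .
\end{align*}
Gronwall's lemma gives, for $j\le T/s^2+1$,
\[
  e_j\le C_T(\kappa+s),\qquad
  G(y_j)\le e^{-(p-1)js^2}G(x)+C_T(\kappa+s).
\]
Parametrize the broken geodesic so that it passes through $y_j$ at time $js^2$.
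Along one step, $f$, $G$ and all inner products change by $O(s)$. The theorem
follows by taking $\kappa$ and $s$ small.
\qed

\subsection{Proof of Corollary~\ref{c:threshold}}

Part (b) is Theorem~\ref{t:finite}, applied to $f$ if $E<0$ and to $-f$ if
$E>0$, with $\gamma$ decreased if necessary.

For (a), we may assume $\gamma<1$. At a minimizer of $f$ the Hessian is
nonnegative, so $D^2f$ has at most one eigenvalue below $-r$. By (G2),
$r\ge2\sigma-o(1)$ there, that is, $\min f\le-E_\infty+o(1)$. Likewise
$\max f\ge E_\infty-o(1)$. So there is $x\in S$ with $|f(x)|\le E_\infty$ and
$|f(x)-E|\le\gamma/2$. Apply Theorem~\ref{t:paths} with $\gamma/2$ and a large
$T$. Once $Ke^{-(p-1)t/2}\le\gamma/2$, the path stays in $Z_E(\gamma)$. Take $n$
later times at mutual distances at least $2\log(2/\gamma)$.
\qed

\subsection{Proof of Corollary~\ref{c:depth}}

Take $\gamma$ and $n$ from Theorem~\ref{t:finite} for the pair $(p\eps,\delta)$,
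and let $\theta=\gamma^2/(2K)$. Let $x$ belong to a component as in the
statement. Follow the geodesic from $x$ in the direction $-\nabla f(x)$ for a
length $|\nabla f(x)|/K$. It stays in the component, and it lowers $f$ by at
least $|\nabla f(x)|^2/(2K)$. Hence $|\nabla f(x)|\le\gamma$. The component is
thus a connected subset of $Z(\gamma,p\eps)$.
\qed

\section{Langevin dynamics below the threshold}
\label{s:dynamics}

We prove Theorem~\ref{t:langevin}. Take $\gamma\le1$ and $n_1$ from
Theorem~\ref{t:finite} for the pair $(p\eps/2,\delta)$, and work on the event of
that theorem intersected with $\cG$. Choose $t_0\in(0,1]$ and $\theta$ by
\[
  3K^2t_0\le\min(\gamma/4,\eps/4,\delta),\qquad\theta=t_0\gamma^2/64 .
\]
The third estimate below is the usual consequence of reversibility in the
theory of annealing; compare \cite{HKS89}.

\begin{lemma}
\label{l:steps}
There exists $\beta_0$ such that the following holds for large $N$. For all
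$\beta\ge\beta_0$, $x\in S$ and $t\ge t_0$, each of the inequalities
\begin{gather}
  \label{e:E1}
  \sup_{t'\le t_0}|X_{t'}-x|\le3Kt_0,\\
  \label{e:E2}
  f(X_{t_0})\le f(x)-\int_0^{t_0}|\nabla f(X_{t'})|^2dt'+\theta/2,\\
  \label{e:E3}
  f(X_t)\le f(x)+\theta
\end{gather}
fails with $P_x$-probability at most $e^{-4N}$.
\end{lemma}

\begin{proof}
By It\^o's formula, the drift of $|X_t-x|^2$ is at most $2/\beta+2K|X_t-x|$, and
the drift of $f(X_t)$ is at most $K/\beta-|\nabla f(X_t)|^2$. Up to time $t_0$,
both martingale parts have quadratic variation at most $C/(\beta N)$. For large
$\beta$ they are therefore bounded by $\min(t_0^2,\theta/4)$, except with
probability $e^{-5N}$. This gives \eqref{e:E2}. It also shows that the supremum
$m$ in \eqref{e:E1} satisfies $m^2\le2t_0^2+2Kt_0m$, which gives \eqref{e:E1}.

For \eqref{e:E3}, densities are taken with respect to the uniform probability on
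$S$. The spherical harmonics of degree $\ell$ have dimension at most
$\binom{N+\ell-1}\ell$ and eigenvalue $\ell(\ell+N-2)\ge\ell N/2$. So the
transition density at time $t_0$ of the diffusion with generator
$\Delta/(\beta N)$ is at most
\[
  \sum_{\ell\ge0}\binom{N+\ell-1}\ell e^{-\ell t_0/(2\beta)}
  =\big(1-e^{-t_0/(2\beta)}\big)^{-N}\le(4\beta/t_0)^N .
\]
By Girsanov's formula, the law of $(X_t)_{t\le t_0}$ has density
\[
  \exp\Big\{-\frac{\beta N}2\big(f(X_{t_0})-f(x)\big)
  +\int_0^{t_0}\Big(\frac{\Delta f}2-\frac{\beta N}4|\nabla f|^2\Big)(X_t)\,dt\Big\}
\]
with respect to the law of that diffusion. Hence, on
$\{f\le f(x)+\theta/2\}$, the density of $X_{t_0}$ at $y$ is at most
\[
  e^{KN/2}\,(4\beta/t_0)^N\,e^{\beta N\theta/4}\,e^{-\beta N(f(y)-f(x))}.
\]
The measure $e^{-\beta Nf(y)}dy$ is invariant. Thus this part of the law obeys
the same bound at all later times. The remaining part has mass at most
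$e^{-5N}$, by the proof of \eqref{e:E2}. So \eqref{e:E3} fails with probability
at most
\[
  e^{-5N}+\exp\big\{N\big(K/2+\log(4\beta/t_0)-3\beta\theta/4\big)\big\},
\]
which is at most $e^{-4N}$ for large $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:langevin}]
Divide $[0,e^N]$ into steps of length $t_0$. We use the Markov property and a
union bound over at most $(e^N/t_0+2)^2$ pairs of times. With $P_x$-probability
at least $1-e^{-N}$, the inequalities \eqref{e:E1} and \eqref{e:E2} then hold on
every step, and $f$ rises by at most $\theta$ between any two multiples of
$t_0$. For $\beta=\infty$ these facts hold deterministically and for all times.

Call a step \emph{steep} if $|\nabla f|\ge\gamma/2$ at its start. By
\eqref{e:E1}, $|\nabla f|\ge\gamma/4$ throughout a steep step, so by
\eqref{e:E2} such a step lowers $f$ by at least $3\theta$. Before the next steep
step, $f$ rises by at most $\theta$. As $|f|\le K$, there are at most
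$n_2=\lceil K/\theta\rceil+1$ steep steps. Each of them is contained in a ball
of radius $\delta$.

During the other steps we have $|\nabla f|\le\gamma$ and
\[
  f\le f(x)+\theta+3K^2t_0\le-E_\infty-\eps/2 .
\]
A maximal run of such steps is therefore a connected subset of
$Z(\gamma,p\eps/2)$, and is contained in $n_1$ balls of radius $\delta$. There
are at most $n_2+1$ runs. The theorem follows with $n=n_2+(n_2+1)n_1$.
\end{proof}

\appendix
\section{The semicircle law at all points}
\label{a:hessian}

We prove Lemma~\ref{l:good}. The principle is that deviations of the spectrum
cost $N^2$, while the sphere has entropy of order $N$. It is used in
\cite{ABC13} for critical points and in \cite{Sub21} for all points.

\begin{proof}[Proof of Lemma~\ref{l:good}]
The norm of a $p$-linear form is at most twice its maximum over $p$-tuples from
a $1/(2p)$-net of $S$. Such a net can be chosen with at most $(1+4p)^N$ points.
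By a union bound, all the coupling tensors have norm at most $C\sqrt N$ with
probability at least $1-e^{-N}$. This implies (G1).

For fixed $x\in S$, differentiating the covariance shows that the restriction of
$D^2f(x)$ to $x^\perp$ is a GOE matrix of size $N-1$, with off-diagonal variance
$\sigma^2/N$; see \cite[Lemma 3.2]{ABC13}. By \cite[Theorem 1.1]{BG97}, the
empirical spectral measure of such a matrix satisfies a large deviation
principle for the weak topology, with speed $N^2$ and a good rate function
vanishing only at $\nu$. The distribution function of $\nu$ is Lipschitz, and
passing from the restriction to $D^2f(x)$ changes the eigenvalue counts by at
most one. Hence, for each $\kappa\in(0,1)$ and large $N$, the distribution
function of the eigenvalues of $D^2f(x)$ is uniformly within $\kappa$ of that of
$\nu$, except with probability $e^{-c(\kappa)N^2}$.

Take a union bound over a $\kappa$-net of $S$ with at most $(3/\kappa)^N$
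points. Under (G1), the eigenvalues of $D^2f$ move by at most $K_0\kappa$ between
a point of $S$ and the nearest point of the net. So the distance between the
distribution functions is at most $C\kappa$ everywhere on $S$, outside a further
event of probability $(3/\kappa)^Ne^{-c(\kappa)N^2}\le e^{-N}$. It remains to
let $\kappa$ tend to zero slowly with $N$.
\end{proof}

\end{document}
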